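\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ex}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\sX}{\mathsf X}
\newcommand{\sE}{\mathsf E}
\newcommand{\dm}{\,d\mathfrak m}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\zTr}{\operatorname{0-Tr}}
\newcommand{\Step}[1]{\smallskip\noindent\textbf{Step #1.}}
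\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\fp}{f.p.}
\renewcommand{\Re}{\operatorname{Re}}

\title[Poisson formula for analytic ends]{A Poisson formula for the wave propagator on asymptotically hyperbolic manifolds with analytic ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We express the renormalized wave trace as a sum over resonances on every even asymptotically hyperbolic manifold whose metric is analytic in the normal variable near infinity. The formulae of Guillop\'e--Zworski, Perry, Guillarmou--Naud and Borthwick assume constant curvature outside a compact set. Here there is no assumption of constant curvature or of symmetry.

As a consequence, in every dimension $n\ge2$ and under an explicit condition that holds generically, a disc of large radius $r$ contains at least $cr^n$ resonances. This matches the upper bound of J\'ez\'equel.
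\end{abstract}

\maketitle

\section{Introduction}

The wave trace of a closed Riemannian manifold is a sum of exponentials indexed by the eigenvalues of the Laplacian. For an open system one looks for an identity of the same shape, with a renormalized trace on one side and the scattering resonances on the other. Such identities are called Poisson formulae, and they are a principal source of lower bounds on the number of resonances. For compactly supported perturbations of odd-dimensional Euclidean space they go back to Lax--Phillips and Melrose; see \cite[\S3.10]{DZ}.

On an even asymptotically hyperbolic manifold both sides have long been available. Resonances were defined by Mazzeo--Melrose \cite{MM} and Guillarmou \cite{Gu1}, and the renormalized wave trace by Joshi--S\'a Barreto \cite{JS}. An identity between them has been proved when the curvature is constant outside a compact set: by Guillop\'e--Zworski \cite{GZ} for surfaces, by Perry \cite{Pe} and Guillarmou--Naud \cite{GN} for convex co-compact quotients, and by Borthwick \cite{Bo} for compactly supported perturbations of conformally compact hyperbolic manifolds. For other ends, Borthwick--Philipp \cite{BP} counted resonances in the warped-product case, Guillarmou \cite{Gu3} proved a Kre\u{\i}n formula in even dimensions, and J\'ez\'equel \cite{Je} proved the upper bound $O(r^n)$ for real-analytic ends. To our knowledge, neither a Poisson formula nor a matching lower bound has been known for general analytic ends.

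We obtain both by following an idea of Oltman and Pineau \cite{OP}. They treat potentials on the line that are convergent series in a decaying exponential. They estimate all Taylor coefficients of the outgoing solutions at infinity, and normalize so that the Wronskian is an entire function of finite order. Factoring it gives a Poisson formula, with a correction that comes from the normalization. We carry out this plan without separating variables.

\subsection{Trace formula for manifolds with analytic ends}
Let $\overline M$ be a compact manifold of dimension $n=d+1\ge2$, with interior $M$, boundary $Y$ and boundary defining function $x$. We assume that $\{x\le1\}$ is a collar $[0,1]\times Y$ on which
\begin{equation}\label{metric}
g=\frac{dx^2}{4x^2}+\frac{h(x)}{x},
\end{equation}
where $h(x)$ is a smooth family of metrics on $Y$. This is the definition of an even asymptotically hyperbolic metric, with $x$ the square of the usual defining function. We also assume that
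\begin{equation}\label{hyp}
\|\p_x^ih(x)\|_{C^2(Y)}\le C^{i+1}i!,\qquad i\ge0,\quad 0\le x\le1 .
\end{equation}
After $x$ is multiplied by a constant, \eqref{hyp} holds for the analytic ends of \cite{Je}, for warped-product ends, and for ends of constant curvature. Away from the collar, $g$ is an arbitrary smooth metric.

Put $\cC=C^\infty(\overline M)$, and let $\dot\cC$ consist of the functions vanishing to infinite order at $Y$. The resolvent
\[
R(\nu)=(\Delta_g-\tfrac{d^2}4+\nu^2)^{-1}\colon\dot\cC\to C^\infty(M),\qquad \Re\nu>\tfrac d2,
\]
continues meromorphically to $\mathbb C$ with poles of finite rank \cite{MM,Gu1,Va}.

\begin{defi}\label{def:mult}
The \emph{resonances} are the poles of $R(\nu)$. The multiplicity of $\nu_1$ is the dimension of the space of principal parts at $\nu_1$ of $R(\nu)f(\nu)$, where $f$ is a polynomial with values in $\dot\cC$. We write $\Res(g)$ for the resonances repeated by multiplicity.
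\end{defi}

For $\nu_1\ne0$ this is the usual multiplicity, the rank of the residue of $\nu R(\nu)$; see Appendix \ref{app:mult}. The formula also involves integers $q_j=\dim\ker Q_j$. Here $Q_j$ is an elliptic operator on $Y$ determined by the Taylor series of $h$, which we describe in \S\ref{s:Q}.

Let $U(t)=\cos\big(t\sqrt{\Delta_g-d^2/4}\big)$. For $\varphi\in C_c^\infty((0,\infty))$ the operator $U(\varphi)=\int\varphi(t)U(t)\,dt$ has a smooth kernel. Its \emph{$0$-trace} is the finite part
\[
\zTr U(\varphi)=\fp_{\e\to0}\int_{x>\e}U(\varphi)(p,p)\,d\!\vol_g(p).
\]
Define $V_g$ and $L_g$ as in \cite{Gr}, by
\[
\vol_g\{x>\e^2\}=\sum_{0\le i<d/2}c_i\e^{2i-d}+L_g\log(1/\e)+V_g+o(1),
\]
and put
\begin{equation}\label{beta}
\beta_g=\begin{cases}(-1)^{n/2}\pi^{-(n+1)/2}\,\Gamma(\frac{n+1}2)\,V_g,& n\text{ even},\\[2pt]
\frac12(-1)^{d/2}\pi^{-d/2}\,(d/2)!\,L_g,& n\text{ odd}.\end{cases}
\end{equation}

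\begin{theorem*}[Main result]
Suppose that $g$ satisfies \eqref{metric} and \eqref{hyp}. Then, as distributions on $t>0$,
\begin{equation}\label{main}
\zTr U(t)=\tfrac12\sum_{\nu\in\Res(g)}e^{\nu t}+\tfrac12\sum_{j\ge1}q_je^{-jt}+\cA(t).
\end{equation}
If $n$ is even, then $\cA=0$. If $n$ is odd, then $\cA(t)=\mathsf p(\coth(t/2))$ for a polynomial $\mathsf p$ of degree at most $n$. Its coefficients are integrals over $Y$ of local expressions in $\p_x^ih(0)$, $i\le d/2$, and $t^n\cA(t)\to-\beta_g$ as $t\to0$.
\end{theorem*}

The last two terms of \eqref{main} are analytic in $t>0$. Thus the resonances determine the singularities of the wave trace at positive times.

\begin{ex}
For $\mathbb H^n$ we have $h(x)=(1-x/4)^2g_{\mathbb S^d}$. On $\mathbb H^2$, $V_g=-2\pi$, $q_j=0$, and $-j-\frac12$ is a resonance of multiplicity $2j+1$ for each $j\ge0$. Both sides of \eqref{main} equal $\cosh(t/2)/(4\sinh^2(t/2))$. On $\mathbb H^3$ there are no resonances, the left side vanishes, and $q_j=j^2$. Hence
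\[
\cA(t)=-\frac{\cosh(t/2)}{8\sinh^3(t/2)},
\]
in agreement with $L_g=-2\pi$ and $\beta_g=1$.
\end{ex}

When $d=0$, the computation of \S\ref{s:trace} gives $-\frac14\coth(t/2)=-\frac14-\frac12(e^t-1)^{-1}$ for each end. This is the correction found in \cite{OP} for decay rate $2$.

\subsection{Lower bounds on the number of resonances}
Let $N(r)$ be the number of $\nu\in\Res(g)$ with $|\nu|\le r$, and put
\[
N^{\rm sc}(r)=N(r)+\sum_{j\le r}q_j,\qquad \bar q=\limsup_{r\to\infty}r^{-n}\sum_{j\le r}q_j .
\]

\begin{theorem}[Optimal lower bound]\label{t:lower}
Suppose that $g$ satisfies \eqref{metric} and \eqref{hyp}. Then $\bar q<\infty$, and the following hold for some $c,C>0$ and all large $r$.
\begin{enumerate}
\item If $\beta_g\ne0$, then $cr^n\le N^{\rm sc}(r)\le Cr^n$.
\item If $\beta_g\notin[0,\frac{n!}2\bar q]$, then $cr^n\le N(r)\le Cr^n$.
\end{enumerate}
\end{theorem}

The new content is the lower bound; for ends that are analytic in all variables, the upper bound on $N(r)$ is the theorem of \cite{Je}. For ends of constant curvature, lower bounds of order $r^n$ are in \cite{GZ,Pe,Bo}, and \cite{BCHP} shows that the order of growth is $n$ for generic perturbations.

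The right endpoint in (2) cannot be allowed, since $\mathbb H^3$ has $\beta_g=\frac{3!}2\bar q$. The number $\bar q$ depends only on the end. So in even dimensions, (2) applies to \emph{every} analytic end and every filling of sufficiently large volume. The theorem gives no lower bound when $\beta_g=0$.

\subsection{The operators $Q_j$}\label{s:Q}
Let $dy$ be the volume density of $h(0)$, and write that of $h(x)$ as $J\,dy$. Put $\Phi=J^{1/2}x^{-d/4}$ on the collar, and extend $\Phi$ to a positive smooth function on $M$. The operator
\[
H=\Phi(\Delta_g-\tfrac{d^2}4)\Phi^{-1}
\]
is self-adjoint with respect to $d\mathfrak m=2\Phi^{-2}d\!\vol_g$. It has the form $\nabla^*\nabla+xW$ with $W\in\cC$, where the adjoint is taken with respect to $g$ and $d\mathfrak m$. On the collar, $d\mathfrak m=x^{-1}dx\,dy$ and
\begin{equation}\label{H}
\begin{gathered}
H=-4(x\p_x)^2+xA(x),\\
A(x)=J^{1/2}\Delta_{h(x)}J^{-1/2}+4J^{-1/2}\big[(x\p_x^2+(1-\tfrac d2)\p_x)J^{1/2}\big].
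\end{gathered}
\end{equation}
Equivalently, $A(x)=-\operatorname{div}_{dy}(h(x)^{-1}\nabla_y\,\cdot\,)+W$.

Write $A(x)\sim\sum A_ax^a$. A series $x^{\nu/2}\sum v^{(i)}x^i$ is a formal solution of $(H+\nu^2)u=0$ exactly when
\begin{equation}\label{rec}
4i(i+\nu)v^{(i)}=\sum_{a=0}^{i-1}A_av^{(i-1-a)},\qquad i\ge1 .
\end{equation}

\begin{defi}
At $\nu=-j$, the equations \eqref{rec} with $i<j$ determine $v^{(1)},\dots,v^{(j-1)}$ from $v^{(0)}$. We write the right side of the $j$th equation as $Q_jv^{(0)}$.
\end{defi}

The leading part of $Q_j$ is a nonzero real multiple of $\Delta_{h(0)}^j$, so $Q_j$ is elliptic of index zero. Up to a constant it is the operator $p_{2j}$ of Graham--Zworski \cite{GrZ}. Guillarmou \cite{Gu2} showed that $q_j$ measures the difference between scattering poles and resonances at $-j$. In one dimension, $q_j\neq0$ is the resonant condition of \cite{OP}.

\begin{prop}[Generically $\bar q=0$]\label{p:gen}
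Replace $h$ by $sh$. For all but countably many $s>0$, every $q_j$ is at most the number of components of $Y$.
\end{prop}
\begin{proof}
The substitution leaves $J$ unchanged and divides the first term of $A(x)$ in \eqref{H} by $s$. So $s^jQ_j$ is a polynomial in $s$ with fixed principal symbol, and it equals a nonzero multiple of $\Delta_{h(0)}^j$ at $s=0$. The kernel of a holomorphic Fredholm family has minimal dimension outside a discrete set.
\end{proof}

The condition $\beta_g\ne0$ is open and dense. Indeed, $V_g$ can be varied by changing $g$ on a compact set, and $L_g$ by multiplying $h$ by $1+\e x^{d/2}$. In this sense $N(r)\asymp r^n$ is the generic behavior.

\subsection{Outline of proof}
\begin{enumerate}
\item We estimate the first $k$ normal derivatives of outgoing solutions simultaneously, with constants independent of $k$ for $|\nu|\lesssim k$ (\S\ref{s:est}). This replaces the bounds on Taylor coefficients in \cite{OP}. Commuting with normal derivatives is due to Warnick \cite{Wa}, and norms summing many such derivatives appear in Gajic--Warnick \cite{GW}.
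\item There is no free operator to compare $H$ with. We compare the operators $H_z=H+zx$, $z\ge0$, with one another. A finite difference in $z$, as in Pauli--Villars regularization \cite{PV}, yields a determinant of finite order, which replaces the Wronskian (\S\ref{s:det}).
\item Factoring this determinant shows that the error in the Poisson formula for $H_z$ is a polynomial in $z\in\Z_{\ge0}$ (\S\ref{s:trace}).
\item As $z\to\infty$ the resonances leave every disc, and the $0$-trace concentrates at infinity. This determines the polynomial. Its value at $z=0$ is $\cA$.
\item Theorem \ref{t:lower} follows from the behavior of \eqref{main} as $t\to0$, by the method of \cite{GZ}.
\end{enumerate}
Three technical points are left to the appendices.

\smallskip\noindent\textbf{Notation.}
The Laplacian is nonnegative. We write $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ for the product and norm of $L^2(Y,dy)$, $M_1=\{x\ge1\}$, and $v_j=\p_x^jv$. The Schatten classes are $\mathfrak S_p$, and $\det_m$ is the regularized determinant \cite[Chapter 9]{Si}. Constants $c,C>0$ never depend on $k$.

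\section{Analysis of outgoing solutions}

Choose a real $F\in C^\infty(M)$ with $F=\frac12(\log x+1-x)$ on the collar and $|\nabla F|\le\frac12$ on $M_1$. This is possible because $\nabla F=0$ at $x=1$. Put
\[
P(\nu)=x^{-1}e^{-\nu F}(H+\nu^2)e^{\nu F}.
\]
On the collar,
\begin{equation}\label{P}
P(\nu)=-4\p_xx\p_x+A(x)+\nu\big(2-4(1-x)\p_x\big)+\nu^2(2-x).
\end{equation}
The outgoing solutions of $(H_z+\nu^2)u=0$ are the functions $u=e^{\nu F}v$ with $v\in\cC$ and $(P(\nu)+z)v=0$.

We use the following result of Vasy \cite{Va}, in the form given in \cite[Theorem 3]{Zw}:
\begin{equation}\label{onto}
P(\nu)\colon\cC\to\cC\ \text{ is onto for real }\nu>d/2 .
\end{equation}
(There, an operator that differs from ours by smooth nonvanishing factors is inverted on Sobolev spaces of all positive orders on an extension of $\overline M$.)

By \eqref{hyp}, the functions $h(x)^{-1}$ and $W$ extend holomorphically in $x$ to a neighborhood of $[0,1]$, with values in $C^0(Y)$. Cauchy's estimates give
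\begin{equation}\label{Abound}
|\ip{\p_x^iA(x)f}{f'}|\le C_0^{i+1}i!\,\|f\|_{H^1(Y)}\|f'\|_{H^1(Y)} .
\end{equation}

\subsection{Estimates for normal derivatives}\label{s:est}
Let $k\ge2$ be an integer and $\Lambda\geq1$ a large constant. Define weights on $[0,1]$ by
\begin{equation}\label{phi}
\phi_0=1,\qquad \phi_j=\frac{x(1-x)^2}{j\Lambda k}\,\phi_{j-1},\quad 1\le j\le k .
\end{equation}
For $v\in\cC$ and $0\le j\le k$ put
\[
X_j^2=\int_0^1\phi_j\|v_j\|^2dx,\qquad D_j^2=\int_0^1x\phi_j\|v_{j+1}\|^2dx,\qquad G_j^2=\int_0^1\phi_j\|\nabla_yv_j\|^2dx .
\]
We use the inner product
\[
(v,w)_k=\int_{M_1}v\bar w\,x\dm+\sum_{j=0}^k\int_0^1\phi_j\ip{v_j}{w_j}\,dx,
\]
and we set
\[
\sX^2=(v,v)_k,\qquad \sE=\int_{M_1}|\nabla v|^2\dm+\sum_{j=0}^k(D_j^2+G_j^2),\qquad \|v\|_k^2=\sE+k^2\sX^2 .
\]
Write $(P(\nu)v,w)_k=a_0(v,w)+\nu a_1(v,w)+\nu^2a_2(v,w)$.

\begin{prop}\label{p:est}
If $\Lambda$ is large enough, then for all $k\geq2$ and $v,w\in\cC$,
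\begin{gather*}
|a_i(v,w)|\le Ck^{-i}\|v\|_k\|w\|_k,\qquad i=0,1,2,\\
\Re a_0(v,v)\ge c\,\sE-C\sX^2,\qquad \Re a_1(v,v)\ge0,\qquad \Re a_2(v,v)\ge c\,\sX^2 .
\end{gather*}
\end{prop}

\begin{proof}
\Step1 Differentiating \eqref{P} gives
\begin{align*}
\p_x^jP(\nu)v={}&-4x^{-j}\p_x(x^{j+1}v_{j+1})+\sum_{i=0}^j\binom ji(\p_x^iA)v_{j-i}\\
&+\nu\big((4j+2)v_j-4(1-x)v_{j+1}\big)+\nu^2\big((2-x)v_j-jv_{j-1}\big).
\end{align*}
On $M_1$ we have
\[
xP(\nu)v=Hv+\nu\big((\nabla^*\nabla F)v-2\nabla F\cdot\nabla v\big)+\nu^2(1-|\nabla F|^2)v .
\]
From \eqref{phi} and $j\le k$ we get
\begin{equation}\label{ratio}
\frac{j!}{(j-i)!}\,\phi_j\le\Lambda^{-i/2}\sqrt{\phi_j\phi_{j-i}},\qquad 0\le i\le j .
\end{equation}

\Step2 Consider $a_0$, and integrate by parts. The boundary terms at $x=1$ vanish for $j\ge1$, and for $j=0$ they cancel those from $M_1$. The region $M_1$ contributes $\int(\nabla v\cdot\nabla\bar w+xWv\bar w)\dm$. The first term in $\p_x^jP(\nu)v$ contributes
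\[
4\int_0^1x\phi_j\ip{v_{j+1}}{w_{j+1}}\,dx-8j\int_0^1\frac{x\phi_j}{1-x}\ip{v_{j+1}}{w_j}\,dx .
\]
Since $x\phi_j(1-x)^{-2}\le x\phi_{j-1}/(j\Lambda k)$, the second term is at most $8\Lambda^{-1/2}D_j(v)D_{j-1}(w)$ in absolute value.

By \eqref{Abound} and \eqref{ratio}, the term containing $\p_x^iA$ is at most
\[
C_0(C_0\Lambda^{-1/2})^i\,(G_{j-i}+X_{j-i})(v)\,(G_j+X_j)(w).
\]
For $i=0$ and $w=v$, its real part is at least $cG_j^2-CX_j^2$. For large $\Lambda$, the terms with $i\ge1$ sum to at most $C\Lambda^{-1/2}(\sE+\sX^2)$ when $w=v$, with $C$ independent of $\Lambda$. This proves both claims about $a_0$.

The claims about $a_2$ follow from $2-x\ge1$, $|\nabla F|\le\frac12$ on $M_1$, and \eqref{ratio} with $i=1$. We now fix $\Lambda$.

\Step3 Consider $a_1$. The region $M_1$ contributes $\int\nabla F\cdot(v\nabla\bar w-\bar w\nabla v)\dm$, with no boundary term because $\nabla F=0$ at $x=1$. This satisfies the required bound, and it is imaginary when $w=v$. On the collar put
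\begin{gather*}
I_j(v,w)=\int_0^1(1-x)\phi_j\ip{v_{j+1}}{w_j}\,dx,\\
\widetilde D_j^2=\int_0^1x(1-x)^2\phi_j\|v_{j+1}\|^2dx,\qquad \widetilde X_j^2=\int_0^1x^{-1}\phi_j\|v_j\|^2dx\quad(j\ge1).
\end{gather*}
Then $\widetilde D_j\le D_j$, and $\widetilde D_j^2=(j+1)\Lambda kX_{j+1}^2$ for $j<k$. For $j\ge1$ we have $|I_j(v,w)|\le\widetilde D_j(v)\widetilde X_j(w)$. Since $((1-x)\phi_j)'=(j/x-3j-1)\phi_j$,
\begin{equation}\label{ibp}
-2\Re I_j(v,v)=j\widetilde X_j^2-(3j+1)X_j^2,\qquad j\ge1 .
\end{equation}
So level $j\geq1$ contributes $2j(\widetilde X_j^2-X_j^2)\ge0$ to $\Re a_1(v,v)$. Level $0$ contributes $2\|v|_{x=0}\|^2\ge0$.

From \eqref{ibp} we get $j\widetilde X_j^2\le2\widetilde D_j\widetilde X_j+4jX_j^2$, and hence
\begin{equation}\label{hardy}
\widetilde X_j\le\tfrac2j\widetilde D_j+2X_j .
\end{equation}
Therefore
\begin{align*}
|I_j(v,w)|&\le4\Lambda kX_{j+1}(v)X_{j+1}(w)+2D_j(v)X_j(w),\qquad 1\le j<k,\\
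|I_k(v,w)|&\le\tfrac2kD_k(v)D_k(w)+2D_k(v)X_k(w),\\
|I_0(v,w)|&\le\sqrt{\Lambda k}\,\widetilde X_1(v)X_0(w)\le Ck\,(X_1+X_2)(v)\,X_0(w).
\end{align*}
The remaining terms are at most $(4k+2)X_j(v)X_j(w)$. Summing over $j$ gives the bound on $a_1$.
\end{proof}

The following compactness statement is proved in Appendix \ref{app:poin}.

\begin{lemma}\label{l:poin}
For each $\tau\ge1$, the inequality $\tau^2\sX^2\le C\sE$ holds on a subspace of $\cC$ of codimension at most $Ck\tau^n$. For $\tau=k$ it holds on a subspace of codimension at most $Ck^n$.
\end{lemma}

\subsection{Meromorphic continuation}
Let $\cV_k\subset L^2(x\dm)$ be the completion of $\cC$ in the norm $\|\cdot\|_k$, and let $\cV_k^*$ be its antidual. The map $\jmath v=(v,\cdot)_k$ sends $\cV_k$ to $\cV_k^*$, and $\jmath\cC$ is dense in $\cV_k^*$. By Lemma \ref{l:poin} and the min-max principle, the singular values of $\jmath$ satisfy
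\begin{equation}\label{sv}
s_l(\jmath)\le C(k/l)^{2/n}.
\end{equation}
By Proposition \ref{p:est}, $\jmath(P(\nu)+z)$ extends to a bounded operator $\cP_k(\nu,z)\colon\cV_k\to\cV_k^*$.

That proposition and the Lax--Milgram lemma provide $\gamma>0$, $\nu_0>\frac d2+1$ and $k_0$ such that, for $k\ge k_0$, we have $\gamma k>\nu_0$ and
\begin{align}
&\|\cP_k(\nu,z)^{-1}\|\le C\quad\text{for }|\nu|\le4\gamma k,\ z\ge k^2,\label{inv1}\\
&\cP_k(\nu,z)\text{ is invertible for }\nu\ge\nu_0,\ z\ge0,\quad\text{and }\|\cP_k(\gamma k,z)^{-1}\|\le C.\label{inv2}
\end{align}
We may decrease $\gamma$ if we increase $k_0$ and $C$. Since $\jmath$ is compact, $\cP_k(\cdot,z)$ is a Fredholm family of index zero in $|\nu|<4\gamma k$, with a meromorphic inverse for each $z\ge0$.

\begin{prop}\label{p:mero}
Let $z\ge0$ and $f\in\cC$. The meromorphic function $v(\nu)=\cP_k(\nu,z)^{-1}\jmath f$ does not depend on $k$, its Laurent coefficients at every point belong to $\cC$, and $(P(\nu)+z)v=f$.
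\end{prop}
\begin{proof}
By \eqref{onto} and \eqref{inv2}, $P(\nu_0)$ is a bijection of $\cC$, and $\cP_k(\nu_0,0)^{-1}\jmath=P(\nu_0)^{-1}$ on $\cC$. Expand $\cP_k(\nu,z)^{-1}\jmath f$ in a Neumann series about $(\nu_0,0)$. Its Taylor coefficients lie in $\cC$, do not depend on $k$, and solve the equation formally. So near $(\nu_0,0)$ the function is independent of $k$ and solves the equation in the sense of distributions on $M$. Both properties persist under analytic continuation, first in $z$ along $[0,\infty)$ and then in $\nu$.

Each Laurent coefficient thus lies in every $\cV_k$. By Hardy's inequality it belongs to $C^\infty([0,1);H^1(Y))$. If all the coefficients belong to $C^\infty([0,1);H^s(Y))$, then by \eqref{P} so do their images under $A(x)$, and ellipticity of $A(x)$ raises $s$ by $2$. Hence the coefficients are smooth up to $Y$. They are smooth in $M$ by elliptic regularity.
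\end{proof}

Let $\cN(\nu_1)$ be the space of principal parts at $\nu_1$ of $\cP_k(\nu,z)^{-1}f(\nu)$, where $f$ is a polynomial with values in $\cV_k^*$. It is finite-dimensional, so we may restrict to $f$ with values in the dense subspace $\jmath\cC$. Thus it does not depend on $k$. Let $\cR_z$ be the multiset in which $\nu_1$ occurs $\dim\cN(\nu_1)$ times.

By Gohberg--Sigal theory \cite[\S C.4]{DZ}, $\dim\cN(\nu_1)$ is the order of vanishing of the determinant, or regularized determinant, of any family that differs from $\cP_k(\cdot,z)$ by invertible holomorphic factors.

If $\nu\in\cR_z$, then $(P(\nu)+z)v=0$ for some nonzero $v\in\cC$. If $\Re\nu>0$, then $e^{\nu F}v$ is an $L^2$ eigenfunction of $H_z\ge-d^2/4$. Hence
\begin{equation}\label{half}
\cR_z\subset\{\Re\nu\le d/2\}.
\end{equation}
The next lemma is proved in Appendix \ref{app:mult}.

\begin{lemma}\label{l:mult}
$\cR_0$ consists of $\Res(g)$ together with $q_j$ copies of $-j$ for each $j\ge1$.
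\end{lemma}

We need a version of the bound in \cite{Je} that is uniform in $z$.

\begin{prop}\label{p:count}
For $z\ge0$ and $r\ge1$, at most $Cr^n$ elements of $\cR_z$ satisfy $|\nu|\le r$. For large $z$, none satisfies $|\nu|\le c\sqrt z$.
\end{prop}
\begin{proof}
The second claim is \eqref{inv1} with $k=\lfloor\sqrt z\rfloor$. For the first, it suffices by \eqref{inv1} to count the elements in $|\nu|\le\gamma k$ when $z\le k^2$ and $k$ is large.

Identify $\cV_k^*$ with $\cV_k$. Let $\Pi$ be the orthogonal projection whose kernel is the closure of the second subspace in Lemma \ref{l:poin}. Its rank is at most $Ck^n$. On its kernel, $\Re a_0(v,v)+z\sX^2\ge c\|v\|_k^2$. So $\cP_k(0,z)+C_1\Pi$ is uniformly coercive for a large constant $C_1$. After decreasing $\gamma$, the same is true of $\mathcal B(\nu)=\cP_k(\nu,z)+C_1\Pi$ for $|\nu|\le4\gamma k$.

The holomorphic function $\det(\mathcal B^{-1}\cP_k)=\det(I-C_1\mathcal B^{-1}\Pi)$ is at most $e^{Ck^n}$ in that disc. At $\nu=\gamma k$ its reciprocal $\det(I+C_1\cP_k^{-1}\Pi)$ obeys the same bound, by \eqref{inv2}. Jensen's formula in $|\nu-\gamma k|<3\gamma k$ shows that there are at most $Ck^n$ zeros in $|\nu-\gamma k|\le2\gamma k$.
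\end{proof}

\subsection{The determinant}\label{s:det}
Put $m=n+1$, $\ell=3m+2$ and $e_i=(-1)^i\binom mi$. Then $\sum_{i=0}^me_i(z+i)^a=0$ for $0\le a<m$. For $\Re\nu>d/2$ let $R_z(\nu)=(H_z+\nu^2)^{-1}$ on $L^2(d\mathfrak m)$.

\begin{prop}\label{p:det}
Fix $z\ge0$. For $\Re\nu>d/2$ the operator $T(\nu)=\sum_{i=0}^me_iR_{z+i}(\nu)$ is of trace class, and its trace norm is polynomially bounded on $\Re\nu=\nu_0$. Moreover,
\begin{equation}\label{factor}
(-\p_\nu)^\ell\big(2\nu\Tr T(\nu)\big)=\ell!\sum_{i=0}^me_i\sum_{\nu'\in\cR_{z+i}}(\nu-\nu')^{-\ell-1}.
\end{equation}
\end{prop}

\begin{proof}
\Step1 For real $\nu\in[\nu_0,\gamma k]$ consider the compact operators
\[
S^0(\nu)=\cP_k(\nu,0)^{-1}\jmath\ \text{ on }\cV_k,\qquad B(\nu)=x^{1/2}R_0(\nu)x^{1/2}\ \text{ on }L^2(d\mathfrak m).
\]
The second is compact because $x$ vanishes at infinity.

If $f\in\cC$, then $v=S^0f\in\cC$ by Proposition \ref{p:mero}. The function $e^{\nu F}v$ is in $L^2(d\mathfrak m)$, and $(H+\nu^2)e^{\nu F}v=xe^{\nu F}f$. Since $g$ is complete, $e^{\nu F}v=R_0(\nu)xe^{\nu F}f$. So the map $v\mapsto x^{1/2}e^{\nu F}v$ intertwines $S^0$ with $B$, and therefore also their Riesz projections. This map is bounded and injective with dense range. Hence $S^0$ and $B$ have the same nonzero eigenvalues, with multiplicity.

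Denote these eigenvalues by $1/\lambda_l(\nu)>0$. By \eqref{sv} and Weyl's inequality, the positive operator $B(\nu)$ belongs to $\mathfrak S_{m-1}$.

\Step2 For complex $\nu$ with $\Re\nu>d/2$, write
\[
R_0(\nu)=R_0(\nu_0)^{1/2}\big[(H+\nu_0^2)R_0(\nu)\big]R_0(\nu_0)^{1/2}.
\]
This shows that $B(\nu)$ is holomorphic with values in $\mathfrak S_{m-1}$, and of norm $O(|\nu|^2)$ on $\Re\nu=\nu_0$. For $\zeta\ge0$ the resolvent identity gives
\[
(I+\zeta B)^{-1}=I-\zeta x^{1/2}R_\zeta x^{1/2},\qquad R_\zeta=R_0-\zeta R_0x^{1/2}(I+\zeta B)^{-1}x^{1/2}R_0 .
\]
Hence $T=-R_0x^{1/2}b(B)x^{1/2}R_0$, where
\[
b(u)=\sum_ie_i\frac{z+i}{1+(z+i)u}=(-u)^{m-1}\sum_ie_i\frac{(z+i)^m}{1+(z+i)u}.
\]
This proves the trace class assertions. Define
\[
\mathfrak D(\nu)=\prod_{i=0}^m{\det}_m\big(I+(z+i)B(\nu)\big)^{e_i}.
\]
The regularizing terms are polynomials in $z+i$ of degree less than $m$, so they cancel. Since $B'=-2\nu x^{1/2}R_0^2x^{1/2}$,
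\begin{equation}\label{logD}
\mathfrak D'/\mathfrak D=\Tr\big(b(B)B'\big)=2\nu\Tr T(\nu).
\end{equation}

\Step3 Let $k^2>z+m$, and put
\[
S(\nu)=\cP_k(\nu,k^2)^{-1}\jmath,\qquad \zeta_i=k^2-z-i,\qquad f_{k,i}(\nu)={\det}_m\big(I-\zeta_iS(\nu)\big).
\]
We have $I-\zeta_iS=\cP_k(\nu,k^2)^{-1}\cP_k(\nu,z+i)$. So $f_{k,i}$ is holomorphic in $|\nu|<4\gamma k$, and its zeros there are the elements of $\cR_{z+i}$. By \eqref{sv} and \eqref{inv1}, $\|\zeta_iS\|_{\mathfrak S_m}^m\le Ck^{3m}$. Thus $\log|f_{k,i}|\le Ck^{3m}$.

For real $\nu\in[\nu_0,\gamma k]$, the nonzero eigenvalues of $S=S^0(I+k^2S^0)^{-1}$ are $(\lambda_l+k^2)^{-1}$. The regularizing terms cancel again, and $\sum e_i=0$. Therefore
\begin{equation}\label{same}
\prod_if_{k,i}(\nu)^{e_i}=\prod_l\prod_i(\lambda_l+z+i)^{e_i}=\mathfrak D(\nu).
\end{equation}
At $\nu=\nu_0$, the numbers $u_l=\zeta_i/(\lambda_l+k^2)$ satisfy $0<u_l\le1-ck^{-2}$. So
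\[
\log f_{k,i}(\nu_0)=-\sum_l\sum_{a\ge m}\frac{u_l^a}a\ge-Ck^2\sum_lu_l^m\ge-Ck^{3m+2}.
\]

\Step4 We use Landau's lemma \cite[\S3.9, Lemma $\alpha$]{Ti}. If $f$ is holomorphic and $|f|<e^K|f(\nu_0)|$ on $|\nu-\nu_0|\le\rho$, with $K>1$, then on $|\nu-\nu_0|\le\rho/4$
\[
\frac{f'}f(\nu)-\sum_{f(\nu')=0,\ |\nu'-\nu_0|\le\rho/2}\frac1{\nu-\nu'}=O(K/\rho).
\]
Apply this to $f_{k,i}$ with $\rho=\gamma k$ and $K=Ck^{3m+2}$. By Cauchy's estimates, the $\ell$th derivative of the left side at a fixed $\nu$ is $O(k^{3m+1-\ell})=O(k^{-1})$. Sum with coefficients $e_i$, use \eqref{logD} and \eqref{same}, and let $k\to\infty$. The sums over zeros converge by Proposition \ref{p:count}. We obtain \eqref{factor} for real $\nu>\nu_0$, and then for $\Re\nu>d/2$ by analyticity.
\end{proof}

\section{Proof of the trace formula}\label{s:trace}

Fix $\varphi\in C_c^\infty((0,\infty))$, and put
\begin{gather*}
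f(\lambda)=\int\varphi(t)\cos(t\sqrt\lambda)\,dt,\qquad \tilde\varphi(\nu)=\int\varphi(t)e^{\nu t}\,dt,\\
\omega(w)=(2\pi)^{-n}\int_{\R^n}f(|\xi|^2+w)\,d\xi .
\end{gather*}
The function $\tilde\varphi$ decays faster than any power of $|\nu|$ in $\Re\nu\le\nu_0$. Replacing $\varphi$ by $\varphi_\hbar(t)=\hbar^{-1}\varphi(t/\hbar)$ replaces $f(\lambda)$ by $f(\hbar^2\lambda)$.

We regard the restriction of a kernel to the diagonal as a density. It is then unaffected by the conjugation by $\Phi$, so $\zTr U(\varphi)=\zTr f(H)$. The next two lemmas are proved in Appendix \ref{app:kernel}.

\begin{lemma}\label{l:kernel}
There are $x_1\in(0,1)$ and a smooth function $\kappa(x,w,\hbar)$ on $[0,x_1]\times[0,\infty)\times[0,1]$, rapidly decreasing in $w$ with all its derivatives, such that for $z\ge0$, $0<\hbar\le1$ and $0<\e<x_1$,
\[
\int_{\e<x<x_1}f(\hbar^2H_z)(p,p)=\hbar^{-n}\int_\e^{x_1}\kappa(x,\hbar^2zx,\hbar)\,x^{-d/2-1}dx .
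\]
We have $\kappa(x,w,0)=\frac12\omega(w)\int_YJ\,dy$. The integral over $\{x\ge x_1\}$ is $O(z^{-\infty})$ when $\hbar=1$. When $z=0$, it equals $\hbar^{-n}(\omega(0)\vol_g\{x\ge x_1\}+O(\hbar))$.
\end{lemma}

Let $\kappa_i(w,\hbar)$ be the coefficient of $x^i$ in the Taylor series of $\kappa$ at $x=0$.

\begin{lemma}\label{l:bessel}
Let $d$ be even, and put $\sigma(t)=4\sinh^2(t/2)$. Then
\[
\kappa_{d/2}(w,1)=-\int\varphi'(t)\sum_\alpha\mathsf p_\alpha(\coth\tfrac t2)\,\psi_\alpha(w\sigma(t))\,dt .
\]
The sum is finite and independent of $\varphi$. Each $\psi_\alpha(u)$ has the form $u^a\p_u^bJ_0(\sqrt u)$ with $a,b\in\Z_{\ge0}$, where $J_0$ is the Bessel function. Each $\mathsf p_\alpha$ is a polynomial whose coefficients are integrals over $Y$ of local expressions in $\p_x^ih(0)$, $i\le d/2$.
\end{lemma}

\begin{proof}[Proof of the main result]
Define
\[
\cE(z)=\zTr f(H_z)-\tfrac12\sum_{\nu\in\cR_z}\tilde\varphi(\nu).
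\]
The sum converges absolutely by \eqref{half} and Proposition \ref{p:count}. By Lemma \ref{l:mult}, our task is to compute $\cE(0)$.

\Step1 We show that $\cE$ is a polynomial on $\Z_{\ge0}$. By Laplace inversion and the spectral theorem,
\[
\sum_ie_if(H_{z+i})=\frac1{2\pi i}\int_{\Re\nu=\nu_0}\tilde\varphi(\nu)\,\nu\,T(\nu)\,d\nu .
\]
The integral converges in trace norm by Proposition \ref{p:det}. The trace of the left side is the limit of the integrals of its smooth kernel over the diagonal in $\{x>\e\}$. So it equals $\sum e_i\zTr f(H_{z+i})$.

Write $\varphi=t^\ell\chi$, so that $\tilde\varphi=\p_\nu^\ell\tilde\chi$. Integrating by parts and using \eqref{factor}, we get
\begin{align*}
\sum_ie_i\zTr f(H_{z+i})&=\frac12\sum_ie_i\sum_{\nu'\in\cR_{z+i}}\frac{\ell!}{2\pi i}\int_{\Re\nu=\nu_0}\frac{\tilde\chi(\nu)\,d\nu}{(\nu-\nu')^{\ell+1}}\\
&=\frac12\sum_ie_i\sum_{\nu'\in\cR_{z+i}}\tilde\varphi(\nu').
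\end{align*}
The sum and integral may be interchanged because $|\nu-\nu'|\ge c(1+|\nu'|)/|\nu|$ on the contour. Each integral is evaluated by moving the contour to the left.

Thus $\sum_ie_i\cE(z+i)=0$ for all $z\ge0$. So $\cE$ agrees on $\Z_{\ge0}$ with a polynomial of degree less than $m$.

\Step2 We let $z\to\infty$. By Proposition \ref{p:count}, the sum over $\cR_z$ is $O(z^{-\infty})$. In Lemma \ref{l:kernel}, take $\hbar=1$ and expand $\kappa$ in its first variable up to order $\lfloor d/2\rfloor$. The remainder contributes $O(z^{-1/2})$. Substituting $w=zx$ in the other terms gives
\begin{equation}\label{expand}
\begin{gathered}
\cE(z)=\sum_{0\le i\le d/2}z^{d/2-i}(c_i-c_i'\log z)+O(z^{-1/2}),\\
c_i=\fp\int_0^\infty\kappa_i(w,1)\,w^{i-d/2-1}dw .
\end{gathered}
\end{equation}
Here $c_i'=0$ if $d$ is odd. If $d$ is even, $c_i'$ is the coefficient of $w^{d/2-i}$ in the Taylor series of $\kappa_i(\cdot,1)$.

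If $d$ is odd, all the powers in \eqref{expand} are non-integers. A polynomial with such an expansion is zero. Hence $\cE(0)=0$, which proves the theorem for even $n$.

If $d$ is even, the logarithmic terms must vanish and the constant terms must agree. Therefore
\begin{equation}\label{Aform}
\kappa_{d/2}(0,1)=0,\qquad \cA(\varphi):=\cE(0)=\int_0^\infty\kappa_{d/2}(w,1)\,\frac{dw}w .
\end{equation}

\Step3 We find the form of $\cA$ for even $d$. Each $\psi_\alpha$ is entire, and for large $u$ it is a sum of terms $e^{\pm i\sqrt u}$ times a symbol. Scaling $w$ gives, locally uniformly in $\sigma>0$,
\begin{equation}\label{mellin}
\fp\int_0^\infty\psi_\alpha(w\sigma)\,\frac{dw}w=C_\alpha-\psi_\alpha(0)\log\sigma .
\end{equation}
At infinity the integral is defined by inserting $e^{-\delta w}$ and letting $\delta\to0$. By Lemma \ref{l:bessel},
\[
\cA(t)=\p_t\Big(\sum_\alpha C_\alpha\mathsf p_\alpha(\coth\tfrac t2)-\log\sigma(t)\sum_\alpha\psi_\alpha(0)\,\mathsf p_\alpha(\coth\tfrac t2)\Big).
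\]
The first identity in \eqref{Aform} holds for every $\varphi$, so the second sum is constant in $t$. Since $\p_t\log\sigma=\coth\frac t2$ and $\p_t\coth\frac t2=\frac12(1-\coth^2\frac t2)$, we conclude that $\cA$ is a polynomial in $\coth\frac t2$. Its coefficients are local, as stated.

\Step4 Apply \eqref{Aform} to $\varphi_\hbar$. This gives $\kappa_{d/2}(0,\hbar)=0$ and
\[
\hbar^n\cA(\varphi_\hbar)=\int_0^\infty\kappa_{d/2}(w,\hbar)\,\frac{dw}w\ \longrightarrow\ \frac{L_g}2\int_0^\infty\omega(w)\,\frac{dw}w\qquad(\hbar\to0).
\]
We used that $L_g$ is the coefficient of $x^{d/2}$ in $\int_YJ\,dy$.

Inside the forward light cone of $\R^{1+n}$, the retarded fundamental solution of $\Box+w$ is
\begin{equation}\label{KG}
E_1=\tfrac12\pi^{-d/2}\,\p_\sigma^{d/2}J_0(\sqrt{w\sigma}),
\end{equation}
where $\sigma$ denotes the squared proper time. Also $\omega(w)=\int\varphi\,\p_t(E_1|_{\sigma=t^2})\,dt$. By \eqref{mellin},
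\begin{align*}
\int_0^\infty\omega(w)\,\frac{dw}w&=-\tfrac12\pi^{-d/2}\int\varphi\,\p_t\big(\p_\sigma^{d/2}\log\sigma\big|_{\sigma=t^2}\big)\,dt\\
&=-(-1)^{d/2}\pi^{-d/2}(d/2)!\int\varphi\,t^{-n}dt .
\end{align*}
So $\hbar^n\cA(\varphi_\hbar)\to-\beta_g\int\varphi\,t^{-n}dt$. Taking $\varphi\ge0$ shows that $\deg\mathsf p\le n$ and that $t^n\cA(t)\to-\beta_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lower}]
The upper bounds and the finiteness of $\bar q$ follow from Proposition \ref{p:count} and Lemma \ref{l:mult}.

Take $\varphi\ge0$ with $\int\varphi\,t^{-n}dt=1$. In polar coordinates we find
\[
\omega(0)=\pi^{-(n+1)/2}\,\Gamma(\tfrac{n+1}2)\cos(\pi n/2).
\]
By Lemma \ref{l:kernel}, $\zTr U(\varphi_\hbar)=\hbar^{-n}(V_g\omega(0)+O(\hbar))$. In both parities, \eqref{beta} and \eqref{main} now give
\begin{equation}\label{sing}
\tfrac12\sum_{\nu\in\cR_0}\tilde\varphi(\hbar\nu)=\hbar^{-n}(\beta_g+o(1)).
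\end{equation}
We have $|\tilde\varphi(\hbar\nu)|\le C(1+\hbar|\nu|)^{-n-1}$ on $\cR_0$. By the upper bound, the terms with $|\nu|>\rho/\hbar$ contribute at most $C\rho^{-1}\hbar^{-n}$. If $\beta_g\ne0$, fix $\rho$ so large that this is less than $\frac12|\beta_g|\hbar^{-n}$. The other terms are bounded, so $N^{\rm sc}(\rho/\hbar)\ge c\hbar^{-n}$ for all small $\hbar$. This proves (1).

For (2), note that as $t\to0$,
\[
0\le\sum_jq_je^{-jt}=t\int_0^\infty e^{-rt}\sum_{j\le r}q_j\,dr\le(n!\,\bar q+o(1))\,t^{-n}.
\]
Subtract these terms from \eqref{sing}. If $\beta_g\notin[0,\frac{n!}2\bar q]$, the remaining sum over $\Res(g)$ has absolute value at least $c\hbar^{-n}$. The same argument then gives $N(\rho/\hbar)\ge c\hbar^{-n}$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{l:poin}}\label{app:poin}

On $M_1$, Weyl's bound for the Neumann problem gives the required inequality after $C\tau^n$ linear conditions. On the collar, expand $v$ in eigenfunctions of $\Delta_{h(0)}$. The components with eigenvalue above $\tau^2$ satisfy $\tau X_j\le G_j$. There are at most $C\tau^d$ other components, so it remains to treat one scalar function $v(x)$. We may take $v$ real, since the conditions imposed below are real.

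\Step1 Fix $j$ and put $s=\sqrt x$. Then
\[
X_j^2=\int_0^1v_j^2\,\varrho\,ds,\qquad D_j^2=\tfrac14\int_0^1(\p_sv_j)^2\varrho\,ds,\qquad \varrho=2s\phi_j(s^2).
\]
The weight $\varrho$ increases up to a point $s_*\in(0,1]$ and decreases afterwards. Require $v_j$ to vanish on $(s_*+\tau^{-1}\Z)\cap[0,1]$. On each interval of the resulting partition, $\varrho$ is monotone and $v_j$ vanishes at the end where $\varrho$ is largest. By Cauchy--Schwarz, $\tau X_j\le2D_j$.

Doing this for every $j\le k$ takes at most $Ck\tau$ conditions. This proves the first assertion.

\Step2 Let $\tau=k$. We use Step 1 for $j=0$ only. In addition we require $v$ to vanish at the points $(i/Kk)^2$, $1\le i<Kk$, where $K\ge16$ is a large fixed integer. These are $O(k)$ conditions in all. For $1\le j\le k$ we split the integral defining $X_j^2$ into three parts.

Where $(1-x)^2\le2j/k$, \eqref{phi} bounds the integral by $2k^{-2}D_{j-1}^2$. This region is all of $[0,1]$ if $j\ge k/2$, so assume $j<k/2$.

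Where $x\le(j/k)^2$, the integral is at most $(j/k)^2\widetilde X_j^2$. By \eqref{hardy} and $X_j^2\le D_{j-1}^2/(jk)$, this is at most $8k^{-2}(D_j^2+D_{j-1}^2)$.

Cover the remaining set by those intervals
\[
I=\Big\{x:\frac{2jl}{Kk}\le\sqrt x\le\frac{2j(l+1)}{Kk}\Big\},\qquad l\in\Z_{\ge0},
\]
which contain one of its points $x_*$. Thus $x_*\ge(j/k)^2$ and $(1-x_*)^2\ge2j/k$. It follows that
\[
|I|\le\frac{5j\sqrt{x_*}}{Kk}\le\frac{1-x_*}2,
\]
and that $x/x_*$ and $(1-x)/(1-x_*)$ lie in $[\frac12,2]$ on $I$. By \eqref{phi},
\[
\frac{\sup_I\phi_j}{\inf_Ix\phi_{2j}}\le\frac2{x_*}\Big(\frac{Cjk}{x_*(1-x_*)^2}\Big)^j\le\frac2{x_*}\Big(\frac{Ck^2}{x_*}\Big)^j .
\]

The function $v$ has $2j+1$ zeros in $I$. By Rolle's theorem, $v_j$ has at least $j$ zeros there, and $v_{2j}$ has at least one. The remainder formula for Lagrange interpolation gives $\sup_I|v_j|\le|I|^j\sup_I|v_{2j}|/j!$. Also $\sup_Iv_{2j}^2\le|I|\int_Iv_{2j+1}^2$. Hence
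\[
\int_Iv_j^2\le\frac{|I|^{2j+2}}{j!^2}\int_Iv_{2j+1}^2\le\frac{25j^2x_*}{K^2k^2}\Big(\frac{Cx_*}{K^2k^2}\Big)^j\int_Iv_{2j+1}^2 .
\]
Combining the last two displays, we get for large $K$
\[
\int_I\phi_jv_j^2\le\frac{50j^2}{K^2k^2}\Big(\frac C{K^2}\Big)^j\int_Ix\phi_{2j}v_{2j+1}^2\le k^{-2}\int_Ix\phi_{2j}v_{2j+1}^2 .
\]
So the third part is at most $k^{-2}D_{2j}^2$. Summing over $j$ gives $k^2\sum X_j^2\le C\sum D_j^2$. \qed

\section{Proof of Lemma \ref{l:mult}}\label{app:mult}

Fix $\nu_1$, take $z=0$, and write $E[[\cdot]]$ for formal power series in $\nu-\nu_1$ with coefficients in $E$. By Proposition \ref{p:mero}, taking the principal part of $P(\nu)^{-1}f$ identifies $\cN(\nu_1)$ with $\cC[[\cdot]]/P\,\cC[[\cdot]]$. Let $\cN_0\subset\cN(\nu_1)$ be the image of $\dot\cC[[\cdot]]$.

On $\dot\cC$ we have
\[
R(\nu)=\Phi^{-1}e^{\nu F}P(\nu)^{-1}x^{-1}e^{-\nu F}\Phi .
\]
This holds for large real $\nu$ as in Step 1 of the proof of Proposition \ref{p:det}, and then everywhere by continuation. The factors to the right and left of $P(\nu)^{-1}$ are automorphisms of $\dot\cC[[\cdot]]$ and $C^\infty(M)[[\cdot]]$ respectively. So $\dim\cN_0$ is the multiplicity in Definition \ref{def:mult}.

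By Borel's lemma, $\cN(\nu_1)/\cN_0$ is the cokernel of $P(\nu)$ on $C^\infty(Y)[[x,\nu-\nu_1]]$. After conjugating away the factor $e^{\nu(1-x)/2}$, the equation $Pv=f$ becomes
\[
-4i(i+\nu)v^{(i)}+\sum_{a=0}^{i-1}A_av^{(i-1-a)}=f^{(i-1)},\qquad i\ge1 .
\]
If $\nu_1$ is not a negative integer, this can always be solved, and the cokernel is zero.

If $\nu_1=-j$, the equations with $i\ne j$ determine all the coefficients from $v^{(0)}$ and $v^{(j)}$. The $j$th equation takes the form
\[
-4j(j+\nu)v^{(j)}+\big(Q_j+O(\nu+j)\big)v^{(0)}=\tilde f ,
\]
where $\tilde f$ is $f^{(j-1)}$ plus a linear function of the earlier coefficients of $f$. It is solvable exactly when $\tilde f|_{\nu=-j}$ is in the range of $Q_j$. So the cokernel is that of $Q_j$, which has dimension $q_j$. \qed

\smallskip
Finally we compare with the usual multiplicity when $\nu_1\ne0$. Use $\zeta=-\nu^2$ as a local coordinate, and put $\mathcal L=\Delta_g-d^2/4$. The principal part $\sum_{a\ge1}u_a(\zeta-\zeta_1)^{-a}$ of $Rf$ satisfies $u_{a+1}=(\mathcal L-\zeta_1)u_a$, so it is determined by $u_1$. For $f\in\dot\cC$ we have $R(\zeta-\zeta_1)f=R(\mathcal L-\zeta_1)f-f$. So the possible values of $u_1$ form exactly the range of the residue of $R$ in the variable $\zeta$.

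\section{The wave kernel near infinity}\label{app:kernel}

\begin{proof}[Proof of Lemma \ref{l:kernel}]
Use local coordinates on $Y$ in which $dy$ is Lebesgue measure. Near $p=(\e^2,y_0)$ put
\[
x=\e^2e^{-2\hbar r},\qquad y=y_0+\e\hbar\eta,\qquad w=\hbar^2z\e^2 .
\]
By \eqref{H}, $\hbar^2H_z$ becomes
\begin{equation}\label{scaled}
-\p_r^2+e^{-2\hbar r}(A_{\e,\hbar}+w),\qquad A_{\e,\hbar}=-\p_\eta\cdot h^{-1}(x,y)\p_\eta+\e^2\hbar^2W(x,y).
\end{equation}
On any fixed ball in $(r,\eta)$, the coefficients are smooth in $(\e,\hbar,y_0)$ for $|\e|$ small and $0\le\hbar\le1$. They are invariant under $(\e,\eta)\mapsto(-\e,-\eta)$.

By finite speed of propagation, the kernel of $f$ of this operator at $(0,0)$ depends only on the coefficients in a fixed ball. Extend the operator from that ball to a large torus, as a smooth family of self-adjoint elliptic operators $\mathcal L+wV$ with $V\ge c>0$.

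By the Helffer--Sj\"ostrand formula, the kernel of $f(\mathcal L+wV)$ is smooth in the parameters. Each derivative is bounded by a power of $1+w$ times a Schwartz seminorm of $f$, cut off below the spectrum. Since $\mathcal L+wV\ge cw-C$, for large $w$ we may cut $f$ off to $\lambda\ge cw/2$, locally in $w$. Its seminorms are then $O(w^{-\infty})$. So the value of the kernel at $(0,0)$ is smooth, and rapidly decreasing in $w$ with all its derivatives. It is even in $\e$, and hence smooth in $\e^2$.

At $\hbar=0$ the operator has constant coefficients, and this value is $J(p)\omega(w)$. At $p$ we have $dr\,d\eta=\frac12\hbar^{-n}x^{-d/2-1}dx\,dy$. Integrating over $Y$ gives $\kappa$.

On the compact set $\{x\ge x_1\}$ the same argument applies, with ordinary coordinates scaled by $\hbar$ and with $w=\hbar^2z$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:bessel}]
Take $\hbar=1$ in \eqref{scaled}. After a linear change of $\eta$ of determinant one, $h(0,y_0)$ is the identity. Put
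\[
Z=(Z_0,Z_1,\eta)=(e^{-r}\sinh t,\ e^{-r}\cosh t,\ \eta).
\]
The wave operator of \eqref{scaled} becomes $e^{-2r}(\p_{Z_0}^2-\p_{Z_1}^2+A_{\e,1}+w)$, and $e^{-2r}=Z_1^2-Z_0^2$. The Taylor series in $\e$ of the second factor is therefore
\[
\Box+w+\sum_{a\ge1}\e^aL_a ,
\]
where $\Box$ is the wave operator of $\R^{1+n}$. Each $L_a$ is a differential operator with polynomial coefficients, homogeneous of degree $a-2$ under dilations of $Z$. For $a\le d$, it involves only $\p_x^ih(0)$ with $i\le d/2$, and their derivatives in $y$ at $y_0$.

Let $K_a(Z,Z')$ be the Taylor coefficients in $\e$ of the retarded fundamental solution, with source at a point $Z'$ where $r=0$ and $\eta=0$. They are the unique retarded solutions of
\[
(\Box+w)K_0=\delta_{Z'},\qquad(\Box+w)K_a=-\sum_{i=1}^aL_iK_{a-i}
\]
in the wedge $Z_1>|Z_0|$. So we may find them by solving these equations on all of $\R^{1+n}$.

Let $E_b=(-\p_w)^{b-1}E_1/(b-1)!$ be the retarded fundamental solution of $(\Box+w)^b$. If $\mathcal Q$ is a differential operator with polynomial coefficients, then
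\[
(\Box+w)\mathcal QE_{b+1}=\mathcal QE_b+[\Box,\mathcal Q]E_{b+1},
\]
and the coefficients of $[\Box,\mathcal Q]$ have lower degree than those of $\mathcal Q$. By induction on that degree and on $a$, each $K_a$ is a finite sum of terms $\mathcal Q(Z,\p_Z)E_b(Z-Z')$. Here $\mathcal Q$ is independent of $w$ and homogeneous of degree $a-2b+2$.

Under $(Z,Z',w)\mapsto(sZ,sZ',s^{-2}w)$, the distribution $E_b(Z-Z')$ has degree $2b-2-d$. So every term of $K_d$ has degree zero. By \eqref{KG}, inside the light cone $K_d$ is a finite sum of terms
\[
\mathsf q(Z,Z')\,\sigma^{-l}\,\psi(w\sigma).
\]
Here $\sigma$ is the squared proper time of $Z-Z'$, $\mathsf q$ is a homogeneous polynomial of degree $2l$, and $\psi$ has the form stated in the lemma.

By invariance under time translation we may take
\[
Z=(\sinh\tfrac t2,\cosh\tfrac t2,0),\qquad Z'=(-\sinh\tfrac t2,\cosh\tfrac t2,0).
\]
Then $\sigma=4\sinh^2(t/2)$, and $\mathsf q\,\sigma^{-l}$ is a polynomial in $\coth(t/2)$. The kernel of the cosine propagator is the $t$-derivative of the retarded kernel, and $\e^d=x^{d/2}$ at $p$. Pairing with $\varphi$ and integrating over $y_0\in Y$ completes the proof.
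\end{proof}

\begin{thebibliography}{BCHP11}

\bibitem[Bo08]{Bo} D. Borthwick, \emph{Upper and lower bounds on resonances for manifolds hyperbolic near infinity}, Comm. Partial Differential Equations \textbf{33} (2008).

\bibitem[BCHP11]{BCHP} D. Borthwick, T. J. Christiansen, P. D. Hislop and P. A. Perry, \emph{Resonances for manifolds hyperbolic near infinity: optimal lower bounds on order of growth}, Int. Math. Res. Not. (2011).

\bibitem[BP14]{BP} D. Borthwick and P. Philipp, \emph{Resonance asymptotics for asymptotically hyperbolic manifolds with warped-product ends}, Asymptot. Anal. \textbf{90} (2014).

\bibitem[DZ19]{DZ} S. Dyatlov and M. Zworski, \emph{Mathematical theory of scattering resonances}, Amer. Math. Soc., 2019.

\bibitem[GW21]{GW} D. Gajic and C. Warnick, \emph{Quasinormal modes in extremal Reissner--Nordstr\"om spacetimes}, Comm. Math. Phys. \textbf{385} (2021).

\bibitem[Gr00]{Gr} C. R. Graham, \emph{Volume and area renormalizations for conformally compact Einstein metrics}, Rend. Circ. Mat. Palermo (2) Suppl. \textbf{63} (2000).

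\bibitem[GrZ03]{GrZ} C. R. Graham and M. Zworski, \emph{Scattering matrix in conformal geometry}, Invent. Math. \textbf{152} (2003).

\bibitem[Gu05a]{Gu1} C. Guillarmou, \emph{Meromorphic properties of the resolvent on asymptotically hyperbolic manifolds}, Duke Math. J. \textbf{129} (2005).

\bibitem[Gu05b]{Gu2} C. Guillarmou, \emph{Resonances and scattering poles on asymptotically hyperbolic manifolds}, Math. Res. Lett. \textbf{12} (2005).

\bibitem[Gu09]{Gu3} C. Guillarmou, \emph{Generalized Krein formula, determinants, and Selberg zeta function in even dimension}, Amer. J. Math. \textbf{131} (2009).

\bibitem[GN06]{GN} C. Guillarmou and F. Naud, \emph{Wave $0$-trace and length spectrum on convex co-compact hyperbolic manifolds}, Comm. Anal. Geom. \textbf{14} (2006).

\bibitem[GZ97]{GZ} L. Guillop\'e and M. Zworski, \emph{Scattering asymptotics for Riemann surfaces}, Ann. of Math. \textbf{145} (1997).

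\bibitem[J\'e24]{Je} M. J\'ez\'equel, \emph{Upper bound on the number of resonances for even asymptotically hyperbolic manifolds with real-analytic ends}, Anal. PDE \textbf{17} (2024); arXiv:2209.06064.

\bibitem[JS01]{JS} M. S. Joshi and A. S\'a Barreto, \emph{The wave group on asymptotically hyperbolic manifolds}, J. Funct. Anal. \textbf{184} (2001).

\bibitem[MM87]{MM} R. Mazzeo and R. B. Melrose, \emph{Meromorphic extension of the resolvent on complete spaces with asymptotically constant negative curvature}, J. Funct. Anal. \textbf{75} (1987).

\bibitem[OP25]{OP} I. Oltman and B. Pineau, \emph{A Poisson formula for the wave propagator on Schwarzschild--de Sitter backgrounds}, arXiv:2512.16054.

\bibitem[PV49]{PV} W. Pauli and F. Villars, \emph{On the invariant regularization in relativistic quantum theory}, Rev. Modern Phys. \textbf{21} (1949).

\bibitem[Pe03]{Pe} P. Perry, \emph{A Poisson summation formula and lower bounds for resonances in hyperbolic manifolds}, Int. Math. Res. Not. (2003).

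\bibitem[Si05]{Si} B. Simon, \emph{Trace ideals and their applications}, 2nd ed., Amer. Math. Soc., 2005.

\bibitem[Ti86]{Ti} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford Univ. Press, 1986.

\bibitem[Va13]{Va} A. Vasy, \emph{Microlocal analysis of asymptotically hyperbolic and Kerr--de Sitter spaces} (with an appendix by S. Dyatlov), Invent. Math. \textbf{194} (2013).

\bibitem[Wa15]{Wa} C. Warnick, \emph{On quasinormal modes of asymptotically anti-de Sitter black holes}, Comm. Math. Phys. \textbf{333} (2015).

\bibitem[Zw16]{Zw} M. Zworski, \emph{Resonances for asymptotically hyperbolic manifolds: Vasy's method revisited}, J. Spectr. Theory \textbf{6} (2016).

\end{thebibliography}

\end{document}
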